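# Branch groups acting properly on cube complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A group has Property PW if it acts metrically properly on a CAT(0) cube complex, possibly of infinite dimension. We construct a finitely generated branch group with this property. It is a just-infinite 2-group on two generators, and all its finitely supported symmetric random walks are Liouville. In the opposite direction, we show that the Basilica group does not have Property PW, which settles a problem of Cornulier.

## 1. Introduction

### Background and main theorem

Let a group $G$ act on a set $Z$. A subset $A\subset Z$ is *commensurated* if the number
$$\nu_A(g)=|gA\,\triangle\, A|$$
is finite for every $g\in G$. Functions of the form $\nu_A$ are called *cardinal-definite*, and $G$ has *Property PW* if one of them is proper. This is equivalent to the existence of a metrically proper action on a CAT(0) cube complex [Cor].

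Property PW is a discrete form of the Haagerup property, which all amenable groups have. It is therefore natural to test it on amenable groups of automorphisms of rooted trees, whose Schreier graphs often provide unbounded cardinal-definite functions. Cornulier [Cor, §2.B] recorded as open whether the Grigorchuk group and the Basilica group have Property PW. Schneeberger [Sch] found actions of Grigorchuk groups on cube complexes with finite stabilizers. He asked whether they are metrically proper, and what happens for other branch groups. Matte Bon, Nekrashevych and Zheng [MNZ] then ruled out Property PW for all finitely generated contracting self-replicating regular branch groups, including the first Grigorchuk group.

This leaves open the case of the Basilica group, which is not branch, and the more basic problem of whether any finitely generated branch group has Property PW. We solve both.

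**Theorem.** *There exists a finitely generated amenable branch group with Property PW.*

The cube complex is necessarily infinite-dimensional, by [Gen, Theorem 2.10]. The difficulty comes from the rigid stabilizers. In the classical examples they contain copies of one fixed element at every depth, and cardinal-definite functions stay bounded on these copies.

### Main results

The precise form of the theorem is the following.

**Theorem 1.** *There is a group $G$, generated by two elements, such that:*

1. *$G$ has Property PW;*
2. *$G$ is a just-infinite branch group, and the order of each of its elements is a power of $2$;*
3. *every finitely supported symmetric probability measure on $G$ is Liouville. In particular, $G$ is amenable.*

We obtain $G$ inside a direct limit of lattices in finite products of trees. At each step, every tree is replaced by many new trees, built from height functions on the old one. The step imposes new relations, which in the limit give torsion and the Liouville property. It creates no new elements of small displacement, provided that displacement is measured at *two* distant base points in each new tree.

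Several known ideas enter the construction:

- Mod 2 homology covers were used as a source of walls by Wise, by Arzhantseva–Guentner–Špakula [AGS] and by Osajda [Osa].
- Recording what lies beyond a wall is the device of Cornulier–Stalder–Valette for wreath products [CSV].
- Approximations of (locally finite)-by-cyclic groups by virtually free groups appear in Olshanskii–Osin–Sapir [OOS].
- The iterated commutator argument in §3.5 is standard for subdirect products; see Bridson–Miller [BM].

Our second result extends the classification of commensurating actions in [MNZ] to a class of groups that need not be branch. The terminology is recalled in §2.2 and §5.

**Theorem 2.** *Let $G\le \operatorname{Aut}(\mathsf X^*)$ be finitely generated, contracting and self-replicating. Suppose that $G$ has a finitely generated normal subgroup $K\neq 1$ such that $K^{\mathsf X}\le K$ and $G/K$ is virtually polycyclic. Let $G$ act faithfully on $G/H$, commensurating an infinite subset $A$ with infinite complement.*

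*Then $H$ is a finite-index subgroup of the stabilizer $G_\xi$ of a boundary point $\xi$. Moreover, $\nu_A$ is at bounded distance from a positive multiple of $\nu_{\widetilde A}$, for a commensurated subset $\widetilde A\subset G/G^0_\xi$.*

**Corollary 3.** *No group as in Theorem 2 has Property PW. In particular, the Basilica group does not have Property PW.*

The proof of Theorem 2 follows the strategy of [MNZ, §4] and uses their theorem on direct products. Theorem 1 is independent of that paper. We do not know whether a group of intermediate growth can have Property PW.

### Organization of the paper

Section 2 collects standard facts. Section 3 contains the inductive step, Theorem 3.3. In Section 4 we pass to the limit and prove Theorem 1. Section 5 proves Theorem 2 and Corollary 3.

## 2. Preliminaries on commensurating actions, trees and random walks

### 2.1. Commensurating actions

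Call a commensurated subset of a transitive $G$-set *essential* if both it and its complement are infinite. If $G$ is finitely generated and commensurates $A\subset Z$, then only finitely many edges of the Schreier graph join $A$ to its complement. Hence only finitely many orbits meet both sets. So every cardinal-definite function on $G$ is at bounded distance from a finite sum of functions given by essential subsets of transitive $G$-sets.

### 2.2. Rooted trees

Let $G$ act faithfully and level-transitively on a locally finite rooted tree in which every vertex has at least two children. The *rigid stabilizer* $\operatorname{RiSt}(v)$ consists of the elements acting trivially outside the subtree below $v$. We write $\operatorname{RiSt}(n)$ for the product of these subgroups over the $n$th level. The group is *branch* if every $\operatorname{RiSt}(n)$ has finite index.

Every non-trivial normal subgroup of $G$ contains the commutator subgroup of some $\operatorname{RiSt}(n)$ [Gri]. In particular, proper quotients of branch groups are virtually abelian.

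We write $G_v^0$ for the subgroup fixing pointwise the subtree below $v$. For a boundary point $\xi$, we write $G_\xi^0$ for the union of the groups $G^0_v$ over the vertices $v$ of $\xi$.

### 2.3. Free actions on trees

An action on a tree is *free* if no non-trivial element preserves a vertex or an edge. For a group $F$, let $F^2$ denote the subgroup generated by all squares.

Suppose that $F$ acts freely on a tree $T$. For vertices $p,q$, let $\phi_F(p,q)$ be the mod 2 one-chain in $F\backslash T$ traced by a path from $p$ to $q$. Since $H_1(F\backslash T;\mathbb F_2)=F/F^2$, for $f\in F$ we have
$$\phi_F(p,fq)=\phi_F(p,q)\iff f\in F^2.\tag{2.1}$$

We will also use two classical facts.

- If a group acts on a tree without inversions and is generated by elements that fix vertices, then the quotient graph is a tree [Ser, §I.5.4].
- (Mader) A finite connected vertex-transitive simple graph of degree $d$ stays connected after the removal of fewer than $d$ edges [GR, §3.3].

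### 2.4. Random walks

A symmetric probability measure $\mu$ on a countable group is *Liouville* if bounded $\mu$-harmonic functions are constant on the subgroup generated by its support. That subgroup is then amenable. If the Shannon entropy $H(\mu)$ is finite, then $\mu$ is Liouville if and only if
$$\operatorname{ent}(\mu)=\lim_t H(\mu^{*t})/t=\inf_t H(\mu^{*t})/t$$
vanishes [KV]. Measures on abelian groups are Liouville. If the walk returns almost surely to a subgroup, then $\mu$ is Liouville if and only if the first-return measure on that subgroup is Liouville [Fur].

**Lemma 2.1.** *Suppose that a finite-index subgroup $Q_0\le Q$ embeds in a finite product of groups, each admitting a homomorphism to $\mathbb Z$ with abelian kernel. Then $\operatorname{ent}(\mu)=0$ for every finitely supported symmetric probability measure $\mu$ on $Q$.*

*Proof.* The first-return measure on $Q_0$ is symmetric and has exponential tails, hence finite entropy. In each factor, its projection to $\mathbb Z$ is recurrent. So the walk in that factor returns to an abelian subgroup, and has zero entropy. By subadditivity of entropy, the first-return measure has zero entropy. Thus it is Liouville, and so is $\mu$. ∎

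## 3. Groups acting on marked forests

### 3.1. Definitions and the inductive step

An *orientation* of a tree is a choice of direction on each edge.

**Definition 3.1.** A *marked forest* consists of the following data.

- A finite disjoint union $\mathcal T=\bigsqcup_{x\in X}T_x$ of regular trees of finite degree at least $5$.
- For each $x$, a pair $\Omega_x=\{\omega,-\omega\}$ of opposite orientations of $T_x$, and a vertex $o_\omega\in T_x$ for each $\omega\in\Omega_x$. We put $\Omega=\bigsqcup_x\Omega_x$.
- A group $\Gamma\le\operatorname{Aut}(\mathcal T)$ that preserves $\Omega$, is transitive on vertices and on edges, and has a product subgroup.

Here a *product subgroup* is a normal subgroup $N=\prod_{x\in X}N_x$ of $\Gamma$ whose index is a power of $2$, where $N_x$ acts freely on $T_x$ and trivially on the other components.

The factors $N_x$ are finitely generated free groups, so $\Gamma$ is finitely generated. If $N$ is a product subgroup, then so is $N^2$. Define the *norm* and the *stable norm* of $g\in\Gamma$ by
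$$\nu(g)=\sum_{\omega\in\Omega}d(go_\omega,o_{g\omega}),\qquad \tau(g)=\lim_{t\to\infty}\frac{\nu(g^t)}t .$$

**Lemma 3.2.** *The function $\nu$ is cardinal-definite and proper. The function $\tau$ takes integer values. If $\tau(g)=0$, then the order of $g$ is a power of $2$.*

*Proof.* The group $\Gamma$ acts on the pairs $(\omega,e)$, where $\omega\in\Omega_x$ and $e$ is an edge of $T_x$. Let $A$ be the set of pairs for which $\omega$ directs $e$ towards $o_\omega$. Then $\nu=\nu_A$. This function is proper on a product subgroup $N$, hence on $\Gamma$.

Let $c$ be a cycle of $g$ on $\Omega$ that meets $\Omega_x$. Let $\lambda_c$ be the translation length of $g^{|c|}$ on $T_x$. Then $\tau(g)=\sum_c\lambda_c$, which is an integer. If it is zero, then $g^{[\Gamma:N]}\in N$ has translation length zero on every component, so it is trivial. ∎

**Theorem 3.3.** *Let $(\Gamma,\mathcal T)$ be a marked forest, $S\subset\Gamma$ a finite symmetric set, and $k\ge1$ an integer. There are a marked forest $(\Gamma',\mathcal T')$, a homomorphism $\rho\colon\Gamma\to\Gamma'$ and a $\Gamma$-equivariant map $X'\to X$, $y\mapsto\hat y$, whose fibres have at least two points, with the following properties.*

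1. *The map $\rho$ sends $\{\nu\le k\}$ onto $\{\nu'\le k\}$ and preserves the norm on this set. Non-trivial elements of $\{\nu\le k\}$ act non-trivially on $X'$.*
2. *We have $\tau'(\rho(s))\le\tau(s)$ for all $s\in S$. Unless $\tau$ vanishes on $S$, one of these inequalities is strict.*
3. *We have $\operatorname{ent}(\rho_*\mu)\le 1/k$ for every symmetric probability measure $\mu$ supported in $S$.*
4. *The restriction of $\rho(g)$ to $T'_y$ depends only on the restriction of $g$ to $T_{\hat y}$. Every element of $\Gamma'$ agrees on each component with some element of $\rho(\Gamma)$, and permutes $X'$ as some element of $\rho(\Gamma)$ does.*
5. *The group $\rho(\Gamma)$ contains a term of the lower central series of a finite-index subgroup of $\Gamma'$.*

The proof occupies the rest of this section.

### 3.2. Heights and slabs

For each $x$, let $o_x$ be one of the two base points in $T_x$. Put
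$$D=\max_\omega d(o_\omega,o_{-\omega}),\qquad b=k+4D|X|,\qquad r=4(b+D)|X|+D .$$

**Lemma 3.4.** *There are product subgroups $N<P$ with $[P_x:N_x]=2$ for all $x$, such that:*

- **(P1)** *$P$ acts trivially on $\Omega$, and non-trivial elements of $P_x$ move every vertex of $T_x$ by more than $2r$;*
- **(P2)** *non-trivial elements of $\{\nu\le k\}$ act non-trivially on the edges of $P\backslash\mathcal T$;*
- **(P3)** *unless $\tau$ vanishes on $S$, some element of $S$ has a positive power $u\in P\setminus N$.*

*Proof.* Starting from a product subgroup, repeatedly take the subgroup generated by squares. This gives a series of product subgroups with trivial intersection. Fix $x$. The stabilizer of $T_x$ acts through a finite 2-group on each successive quotient of the $x$-factors. So the series of $x$-factors has an invariant refinement with steps of index $2$. Transporting it by $\Gamma$, we obtain product subgroups $P(0)>P(1)>\cdots$ with trivial intersection and $[P(i)_x:P(i+1)_x]=2$.

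By properness and cocompactness, $P(i)$ satisfies (P1) and (P2) for all large $i$. If some $s\in S$ has $\tau(s)>0$, take a positive power $u\in P(i)$ of $s$. Increase $i$ until $u\notin P(i+1)$. Set $P=P(i)$ and $N=P(i+1)$. ∎

Let $X'$ be the set of edges of $P\backslash\mathcal T$, and put $\hat y=x$ if $y$ is an edge of $P_x\backslash T_x$. *Whenever $x$ and $y$ occur together below, $x=\hat y$.*

The graph $Y_x=N_x\backslash T_x$ is a double cover of $P_x\backslash T_x$. Let $\zeta$ be its deck involution. Orient $Y_x$ by an element of $\Omega_x$; by (P1), $\zeta$ preserves this orientation. Let $e,\zeta e$ be the two edges above $y$. Define the *height* $h_y\colon T_x\to\mathbb Z$ by
$$h_y(p)=c(e)-c(\zeta e),$$
where $c$ is the integral one-chain in $Y_x$ traced by $[o_x,p]$.

For $g\in\Gamma$ we have $h_{gy}\circ g=\pm h_y+\text{const}$. The sign is negative for $g\in P_x\setminus N_x$. For $n\in N_x$ we have
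$$h_y\circ n=h_y+\chi_y(n),$$
where $\chi_y\colon N_x\to\mathbb Z$ is a homomorphism.

The graph $Y_x$ is simple, vertex-transitive and of degree at least $5$. By Mader's theorem it stays connected after the removal of any four edges. Hence, for distinct $y,z$ over $x$,
$$\text{there is } n\in N_x \text{ with } \chi_y(n)=1 \text{ and } \chi_z(n)=0.\tag{3.1}$$
Moreover, each level set of $h_y$ in $(\ker\chi_y)\backslash T_x$ is a copy of the connected graph $Y_x\setminus\{e,\zeta e\}$, and consecutive level sets are adjacent.

A *slab* of width $w$ and level $j$ is a connected component of the subgraph of $T_x$ spanned by $h_y^{-1}([j-w,j])$. By the preceding paragraph, such a slab attains every height in $[j-w,j]$, and $N_x$ is transitive on the slabs of a given width.

Let $R>4b$ be an integer. It is the last parameter to be chosen, and will be taken large in §3.5. Let $\widetilde T_y$ be the graph whose vertices are the slabs of width $R$. Its edges are the slabs of width $R-1$, each joining the two slabs of width $R$ that contain it.

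**Lemma 3.5.** *The graph $\widetilde T_y$ is a tree.*

*Proof.* The slabs of width $R$ containing a given vertex of $T_x$ form a path, and every edge of $T_x$ lies in such a slab. So $\widetilde T_y$ is connected.

Let $C$ be a slab of width $R-1$ and level $j$. Each component of $T_x\setminus C$ is attached to $C$ by one edge, whose outer endpoint has height $j-R$ or $j+1$. Call the component lower or upper accordingly. No slab of width $R$ meets components of both kinds. Every slab of width $R$ or $R-1$, other than $C$, meets some component. Thus the vertices of $\widetilde T_y$ split into lower and upper ones, and $C$ is the only edge between the two classes. So every edge separates. ∎

Fix a power of two $m>4b$, independent of $R$. Put
$$M_x=\{n\in N_x:\ \chi_z(n)\equiv0 \bmod m\text{ for all $z$ over }x\},\qquad F_y=M_x\cap\ker\chi_y .$$
Then $M=\prod_xM_x$ is a product subgroup.

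Let $K_y$ be the subgroup generated by the elements of $F_y^2$ that preserve some slab of width $R$. It increases with $R$. An element $f\in F_y^2$ preserves any slab containing $[o_x,fo_x]$. Therefore
$$\text{the union of the groups $K_y$ over all $R$ is } F_y^2.\tag{3.2}$$

Set
$$T'_y=K_y\backslash\widetilde T_y,\qquad \mathcal T'=\bigsqcup_{y\in X'}T'_y .$$
The group $K_y$ preserves levels and is generated by elements that fix vertices of $\widetilde T_y$. So $T'_y$ is a tree. We have $gK_yg^{-1}=K_{gy}$ for $g\in\Gamma$. Hence $K_y$ is normal in $M_x$, and we obtain an action $\rho\colon\Gamma\to\operatorname{Aut}(\mathcal T')$. This action is transitive on vertices and on edges.

**Lemma 3.6.** *Every vertex of $T'_y$ has degree at least $8$.*

*Proof.* Put $F=\ker\chi_y$. Let $C$ be a slab of width $R$ and level $j$, and let $p\in C$ have height less than $j$. The level set $\{h_y=j\}$ in $F\backslash T_x$ is connected, with first Betti number at least $2$. For each mod 2 cycle $\sigma$ in this level set, lift a path that goes up from $p$, runs around $\sigma$ and returns. It ends at a vertex $q_\sigma\in C$ of height less than $j$, and the part of $\phi_F(p,q_\sigma)$ in the level set is $\sigma$.

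Since $K_y\le F^2$, (2.1) shows that the slabs of width $R-1$ and level $j-1$ containing the vertices $q_\sigma$ lie in distinct $K_y$-orbits. So at least four edges go down from the image of $C$. By symmetry, at least four go up. ∎

### 3.3. The new group and its base points

Let $\Omega'_y$ consist of the two orientations of $T'_y$ given by increasing and by decreasing level.

Let $\Gamma'$ be the set of all $\gamma\in\operatorname{Aut}(\mathcal T')$ for which there are elements $g_y\in\Gamma$, $y\in X'$, **all in one coset of $M^2$**, such that $\gamma$ agrees with $\rho(g_y)$ on $T'_y$. It is a group, it contains $\rho(\Gamma)$, and it preserves $\Omega'$. Since $M^2$ acts trivially on $X'$, part (4) of Theorem 3.3 holds by construction.

**Lemma 3.7.** *The trees $T'_y$ have finite degree, and $\Gamma'$ has a product subgroup.*

*Proof.* Let $M'$ be the product, over $y\in X'$, of the images of $M_x^2$ in $\operatorname{Aut}(T'_y)$. It is normal in $\Gamma'$, and $\Gamma'/M'$ is a quotient of the finite 2-group $\Gamma/M^2$.

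Choose a power of two $m^*>R$ and put
$$L_y=\{n\in M_x:\chi_y(n)\equiv 0\bmod m^*\}.$$
Let $N'_y$ be the image of $L_y^2$ in $\operatorname{Aut}(T'_y)$. Then $\prod_yN'_y$ is normal in $\Gamma'$, and its index is a power of $2$.

The group $N'_y$ preserves the orientations, so it inverts no edge. Suppose that $n\in L_y^2$ fixes a vertex of $T'_y$. After multiplying $n$ by an element of $K_y\le L_y^2$, we may assume that it preserves a slab $C$ of width $R$. Then $n\in F_y$. For $p\in C$ we have $\phi_{L_y}(p,np)=0$. Since $m^*>R$, the image of $C$ in $F_y\backslash T_x$ embeds in $L_y\backslash T_x$. Thus $\phi_{F_y}(p,np)=0$, so $n\in F_y^2$, and so $n\in K_y$.

Hence $N'_y$ acts freely. It has finitely many orbits of edges, so the degree is finite. ∎

For $\eta\in\Omega'_y$, let $h_\eta\in\{h_y,-h_y\}$ be the height that increases in the direction of $\eta$. For $p\in T_x$, take the slab of width $R$ containing $p$ on which $h_\eta$ is maximal at $p$. Let $\pi_\eta(p)\in T'_y$ be its image. These projections are equivariant:
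$$\pi_{g\eta}(gp)=\rho(g)\pi_\eta(p).$$
The map $\pi_\eta$ sends the edges above $y$ to edges and collapses all other edges. Therefore
$$d(\pi_\eta p,\pi_\eta q)\le\#\{\text{edges of $[p,q]$ above }y\},\tag{3.3}$$
with equality if the right-hand side is at most $1$.

By (P1), the ball $B(o_x,r)$ contains at most one edge above $y$. If there is one, let $\omega\in\Omega_x$ be the orientation for which $h_\eta$ increases along that edge. Otherwise choose $\omega\in\Omega_x$ arbitrarily. Put
$$o_\eta=\pi_\eta(o_\omega).$$
This makes $(\Gamma',\mathcal T')$ a marked forest.

**Lemma 3.8.** *If $\nu(g)\le r-D$, then $\nu'(\rho(g))=\nu(g)$.*

*Proof.* Let $U_x\subset T_x$ be the subtree spanned by the vertices $o_\omega$ and $g^{-1}o_{g\omega}$, for $\omega\in\Omega_x$. Its diameter is at most $\nu(g)+D\le r$. So $U_x\subset B(o_x,r)$ and $gU_x\subset B(o_{gx},r)$.

The term of $\nu'(\rho(g))$ indexed by $\eta\in\Omega'_y$ equals
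$$d\big(\pi_\eta(o_{\omega_1}),\ \pi_\eta(g^{-1}o_{g\omega_2})\big),$$
where $\omega_1$ and $g\omega_2$ are the orientations used to define $o_\eta$ and $o_{g\eta}$. If $U_x$ has no edge above $y$, this term vanishes.

Otherwise $U_x$ has exactly one such edge $e$. Both $\omega_1$ and $\omega_2$ are then the orientation $\omega$ for which $h_\eta$ increases along $e$. The term is $1$ if $e$ separates $o_\omega$ from $g^{-1}o_{g\omega}$, and $0$ otherwise. As $\eta$ runs over $\Omega'_y$, the orientation $\omega$ runs over $\Omega_x$. Summing over $y$ gives $\nu(g)$. ∎

### 3.4. Elements of small norm

The next lemma explains why we use two base points.

**Lemma 3.9.** *Let $q\in T_x$, and let $a$ be an integer with $0\le a<R/2$. Suppose that $d(\pi_\eta o_x,\pi_\eta q)\le a$ for both $\eta\in\Omega'_y$. Then, for $a\le j\le R-a$, the slab of width $R$ and level $j$ containing $o_x$ meets the orbit $K_yq$. Consequently $|h_y(q)|\le a$, and $\phi_{F_y}(o_x,q)$ is supported in $\{|h_y|\le a\}$.*

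*Proof.* The slabs of width $R$ containing a given vertex project to a geodesic of length $R$ in $T'_y$, which joins the two projections of that vertex. The geodesics obtained from $o_x$ and from $q$ have corresponding endpoints at distance at most $a<R/2$. So every vertex of the first geodesic at distance at least $a$ from both ends lies on the second. This is the first assertion.

Moving $q$ by an element of $K_y\le F_y^2$ changes neither $h_y(q)$ nor $\phi_{F_y}(o_x,q)$. Taking $j=a$ bounds the relevant heights above by $a$. Taking $j=R-a$ bounds them below by $-a$. ∎

**Lemma 3.10.** *Let $v\in T_x$. Suppose that $h_y(v)\equiv0\bmod m$ for all but at most $b$ elements $y$ over $x$. Then $v\in M_x\cdot B(o_x,2b)$.*

*Proof.* We use chains in $Y_x$ with coefficients in $\mathbb Z/m$, and write $\bar o,\bar v$ for the images of $o_x,v$. Let $c$ be the chain traced by $[o_x,v]$. The coefficients of $c-\zeta c$ on the two edges above $y$ are $\pm h_y(v)$. So its support has at most $2b$ edges. Its boundary is
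$$\bar v-\zeta\bar v-\bar o+\zeta\bar o .$$

Adjoin the vertex $\bar o$ to this support, and let $U$ be the connected component of $\bar o$. The coefficients of the boundary sum to zero over $U$. By (P1), $\zeta\bar o\notin U$. If $\bar v\notin U$, the sum would be $-1$ or $-2$, which is non-zero modulo $m$. Thus $\bar v\in U$, and $v=nv_0$ with $n\in N_x$ and $v_0\in B(o_x,2b)$.

Let $c_0$ be the chain traced by $[o_x,v_0]$. Then $(1-\zeta)(c-c_0)$ is a cycle supported on at most $6b$ edges. The girth of $Y_x$ exceeds $2r\ge 8b$, so this cycle is zero. Hence $\chi_y(n)\equiv 0\bmod m$ for all $y$ over $x$, that is, $n\in M_x$. ∎

**Proposition 3.11 (Key step).** *Every $\gamma\in\Gamma'$ with $\nu'(\gamma)\le k$ has the form $\rho(g)$, with $\nu(g)\le r-D$.*

*Proof.* Choose elements $g_y$, all in one coset $\mathcal C$ of $M^2$, such that $\gamma$ agrees with $\rho(g_y)$ on $T'_y$. Put
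$$p_y=g_y^{-1}o_{g_yx}\in T_x,\qquad a_y=\sum_{\eta\in\Omega'_y}d(\pi_\eta o_x,\pi_\eta p_y).$$
By (3.3), the sum of $d(o_\eta,\pi_\eta o_x)$ over all $\eta\in\Omega'$ is at most $2D|X|$. The triangle inequality and equivariance then give
$$\sum_{y\in X'}a_y\le k+4D|X|=b .$$

*Step 1: finding $g$.* Fix $x$. The vertices $p_y$, for $y$ over $x$, lie in a single $M_x^2$-orbit. So their image $\bar p$ in $M_x\backslash T_x$, and the chain $\phi=\phi_{M_x}(o_x,p_y)$, do not depend on $y$.

All heights are defined modulo $m$ on $M_x\backslash T_x$. Let $v$ be either $\bar p$ or an endpoint of an edge of $\phi$. The chain $\phi$ is the image of $\phi_{F_y}(o_x,p_y)$ for every $y$. So Lemma 3.9 gives $h_y(v)\equiv0$ whenever $a_y=0$, which holds for all but at most $b$ values of $y$. By Lemma 3.10, $v$ lies in the image of $B(o_x,2b)$.

By (P1), this image spans a tree in $M_x\backslash T_x$. Let $q_x\in B(o_x,2b)$ project to $\bar p$. The chains $\phi$ and $\phi_{M_x}(o_x,q_x)$ lie in this tree and have the same boundary, so they are equal. By (2.1), $p_y\in M_x^2q_x$.

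Since $M^2=\prod_xM_x^2$, we can adjust an element of $\mathcal C$ independently on each component. We obtain $g\in\mathcal C$ with $g^{-1}o_{gx}=q_x$ for every $x$. It satisfies
$$\nu(g)\le 2|X|(2b+2D)=r-D .$$

*Step 2: showing that $\gamma=\rho(g)$.* Fix $y$, and let $n\in M_x^2$ be the $x$-component of $g_y^{-1}g$. Then $p_y=nq_x$. It suffices to prove that $n\in K_y$.

Apply Lemma 3.9 to $p_y$ with $a=2b$. The heights $h_y(p_y)$ and $h_y(q_x)$ lie in $[-2b,2b]$ and are congruent modulo $m>4b$. Hence they are equal, and $n\in F_y$.

The chains $\phi_{F_y}(o_x,p_y)$ and $\phi_{F_y}(o_x,q_x)$ are supported in $\{|h_y|\le2b\}$. This part of $F_y\backslash T_x$ embeds in $M_x\backslash T_x$, where the two chains have the same image. So they coincide, and $n\in F_y^2$.

Finally, let $C$ be the slab of width $R$ and level $2b$ containing $o_x$. It contains $B(o_x,2b)$, hence $q_x$. By Lemma 3.9 it also contains $\kappa p_y=\kappa nq_x$ for some $\kappa\in K_y$. Thus $\kappa n\in F_y^2$ preserves $C$. By definition $\kappa n\in K_y$, and so $n\in K_y$. ∎

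### 3.5. End of the proof of Theorem 3.3

Since $k\le r-D$, part (1) follows from Lemma 3.8, Proposition 3.11 and (P2). Part (4) was noted in §3.3. Both hold for every $R>4b$. We show that each remaining part holds for all sufficiently large $R$.

*Part (2).* Write $\lambda$ for translation length. For $g\in P$ we have
$$\tau(g)=2\sum_x\lambda(g|_{T_x}),\qquad \tau'(\rho(g))=2\sum_y\lambda(\rho(g)|_{T'_y}).$$
Apply (3.3) to $p$ and $g^{2t}p$, and let $t\to\infty$. This gives
$$\sum_{\hat y=x}\lambda(\rho(g)|_{T'_y})\le\lambda(g|_{T_x}).\tag{3.4}$$
Stable norms are homogeneous under positive powers, so $\tau'\circ\rho\le\tau$ on $\Gamma$.

Let $u$ be as in (P3), and choose $x$ with $u_x\in P_x\setminus N_x$. Then $u_x$ reverses every height on $T_x$, so $u_x^2$ preserves every height. Hence $u_x^4\in F_y^2$ for all $y$ over $x$. By (3.2), for large $R$ it lies in all these groups $K_y$. For $g=u^4$, the left side of (3.4) is then zero and the right side is positive. This gives the strict inequality.

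*Part (3).* Let $J=\prod_x\bigcap_{\hat y=x}F_y^2$. This subgroup is normal in $\Gamma$, and $M/J$ embeds in $\prod_yM_{\hat y}/F_y^2$. On the factor indexed by $y$, the homomorphism $\chi_y$ has abelian kernel $F_y/F_y^2$. So Lemma 2.1 applies to $\Gamma/J$.

For a symmetric probability measure $\mu$ supported in $S$, let $\bar\mu$ be its image on $\Gamma/J$. These measures $\mu$ form a compact set, on which the continuous functions $\mu\mapsto 2^{-j}H(\bar\mu^{*2^j})$ decrease to zero. By Dini's theorem there is $t$ such that $H(\bar\mu^{*t})\le t/k$ for all such $\mu$.

By (3.2), for large $R$ the finitely many elements of $J$ that are products of $2t$ elements of $S$ lie in $\ker\rho$. Then $H(\rho_*\mu^{*t})\le H(\bar\mu^{*t})$, and so $\operatorname{ent}(\rho_*\mu)\le1/k$.

*Part (5).* Let $y\ne z$ lie over $x$. By (3.1), $F_yF_z$ has finite index in $M_x$. The quotient $F_yF_z/F_y^2F_z^2$ is finitely generated, solvable and torsion, hence finite. So $F_y^2F_z^2$ has finite index in $M_x$ and is finitely generated. By (3.2), it equals $K_yK_z$ for large $R$. Therefore
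$$H_x=M_x^2\cap\bigcap_{y\ne z\text{ over }x}K_yK_z$$
has finite index in $M_x$. Let $H'$ be the product, over $y\in X'$, of the images of $H_{\hat y}$ in $\operatorname{Aut}(T'_y)$. It has finite index in $\Gamma'$.

Let $y,z_1,\dots,z_c$ be all the elements over $x$; the number $c$ does not depend on $x$. Given $f_1,\dots,f_c\in H_x$, choose $\kappa_i\in K_{z_i}\cap f_iK_y$. The iterated commutator $[\kappa_1,\dots,\kappa_c]$ lies in every $K_{z_i}$. It therefore acts on $T'_y$ as $[f_1,\dots,f_c]$, and trivially on all other components. Thus $\rho(\Gamma)$ contains the $c$th term of the lower central series of $H'$. ∎

## 4. The limit group

*Proof of Theorem 1.* Let $\Gamma_0=C_8*C_2$ act on the 8-regular tree with vertex set $\Gamma_0/C_8$, the involution inverting an edge. The kernel of $\Gamma_0\to C_8\times C_2$ is a product subgroup. Take the two orientations that direct all edges from one class of the bipartition to the other, and choose any base points. This is a marked forest with one component.

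Apply Theorem 3.3 repeatedly, with parameters $S_n$ and $k_n$, to obtain
$$\Gamma_0\xrightarrow{\rho_0}\Gamma_1\xrightarrow{\rho_1}\Gamma_2\longrightarrow\cdots .$$
We choose the integers $k_n$ strictly increasing, with $\nu_n\le k_n$ on $S_n$. Fix an enumeration of each $\Gamma_n$ as it is constructed. Start with $S_0=\{1\}$ and proceed as follows.

- If $\tau_n$ does not vanish on $S_n$, put $S_{n+1}=\rho_n(S_n)$.
- Otherwise, obtain $S_{n+1}$ by adding to $\rho_n(S_n)$ the images of the first $n$ elements of each of $\Gamma_0,\dots,\Gamma_n$, and their inverses.

In the first case the non-negative integer $\sum_{s\in S_n}\tau_n(s)$ strictly decreases. So the second case occurs infinitely often. Consequently, every element of every $\Gamma_i$ has its image in $S_n$ for all large $n$.

Let $\Gamma_\infty$ be the direct limit, let $G_n\le\Gamma_\infty$ be the image of $\Gamma_n$, and put $G=G_0$. For $g\in\Gamma_\infty$, write $g_n\in\Gamma_n$ for a compatible sequence of representatives, defined for large $n$. Numbers in parentheses refer to the parts of Theorem 3.3.

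*Property PW.* By (1), the sequence $\nu_n(g_n)$ is eventually constant. Call its limit $\nu(g)$. Write $\nu_n=\nu_{A_n}$ with $A_n\subset Z_n$. The group $\Gamma_\infty$ acts on the ultraproduct of the sets $Z_n$ along a non-principal ultrafilter. The ultraproduct $A$ of the sets $A_n$ satisfies $|gA\triangle A|=\nu(g)$. So $\nu$ is cardinal-definite.

If $k\le k_n$, repeated use of (1) shows that $\{\nu\le k\}$ is the image of the finite set $\{\nu_n\le k\}$. Thus $\nu$ is proper on $\Gamma_\infty$, and in particular on $G$.

*Torsion.* For each $g\in\Gamma_\infty$ there is $n$ such that $g_n\in S_n$ and $\tau_n$ vanishes on $S_n$. By Lemma 3.2, the order of $g$ is a power of $2$.

*The Liouville property.* A finitely supported symmetric probability measure $\mu$ on $G$ lifts to one on $\Gamma_0$. For large $n$, the image of the lift is supported in $S_n$. Entropy does not increase under homomorphisms, so (3) gives $\operatorname{ent}(\mu)\le1/k_n$. Hence $\operatorname{ent}(\mu)=0$.

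*The branch structure.* The maps $X_{n+1}\to X_n$ define a rooted tree with levels $X_n$. By (4), the permutations of $X_n$ induced by $\Gamma_n$ descend to all earlier levels. So $\Gamma_\infty$ acts on this rooted tree. The action is faithful by the second assertion of (1).

By (4) and induction, every element of $\Gamma_n$ agrees on each component of $\mathcal T_n$ with the image of an element of $\Gamma_0$. Hence $G$ is level-transitive, and in particular infinite.

By (5), $G_n$ contains a term of the lower central series of a finite-index subgroup of $G_{n+1}$. That subgroup is finitely generated and torsion, so its nilpotent quotients are finite. Thus $[G_{n+1}:G_n]<\infty$, and $G$ has finite index in every $G_n$.

Let $\prod_{x\in X_n}N_x$ be a product subgroup of $\Gamma_n$, and let $\bar N_x$ be the image of $N_x$ in $G_n$. By (4), $\bar N_x$ acts trivially outside the subtree below $x$. Hence the subgroup $\operatorname{RiSt}(n)$ of $G$ contains $\prod_x(G\cap\bar N_x)$, which has finite index in $G_n$. Therefore $G$ is branch.

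Finally, a proper quotient of $G$ is finitely generated, torsion and virtually abelian, hence finite. So $G$ is just-infinite. ∎

## 5. The Basilica group

Let $\mathsf X$ be a finite alphabet. The *sections* $g|_v$ of $g\in\operatorname{Aut}(\mathsf X^*)$ are defined by $g(vw)=g(v)g|_v(w)$. Let $G\le\operatorname{Aut}(\mathsf X^*)$ be closed under taking sections.

- $G$ is *contracting* if there is a finite set that contains all sufficiently deep sections of each element of $G$.
- $G$ is *self-replicating* if it is transitive on $\mathsf X$ and $g\mapsto g|_x$ maps the stabilizer of each letter $x$ onto $G$. This implies level-transitivity.

For $K\le G$, let $K_w$ be the copy of $K$ acting below the word $w$, and put $K^{\mathsf X^n}=\prod_{|w|=n}K_w$.

We use the following known results.

**(a)** [MNZ, Lemma 2.2] Let $A$ be an essential subset of a transitive $G$-set. A finitely generated normal subgroup acting with infinite image has finitely many orbits, and $A$ meets each of them in an essential subset.

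**(b)** [MNZ, Theorem 3.1] Let $G_1,G_2$ be finitely generated. If a transitive $(G_1\times G_2)$-set has an essential subset, then one factor acts with finite image, or the whole image is virtually abelian.

**(c)** [MNZ, Proposition 5.18] Let $G$ be finitely generated, contracting and self-replicating, and let $\widetilde A\subset G/G_\xi^0$ be commensurated. There is $C$ such that
$$\nu_{\widetilde A}(g)\le C\sum_{|v|=n}\big\|g|_v\big\|$$
for all $n\ge 1$ and all $g$ fixing the $n$th level pointwise. Here $\|\cdot\|$ is a word length.

**(d)** [Nek, Proposition 4.1] If $G$ is contracting, then $G_\xi/G_\xi^0$ is finite for every boundary point $\xi$.

*Proof of Theorem 2.* The group $K$ is not virtually abelian. Indeed, $K$ is infinite, since it contains every $K^{\mathsf X^n}$. So a finite-index subgroup of $K$ contains an element moving some vertex $w$, and also a non-trivial element of $K_w$. These two elements do not commute.

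The subgroup $K^{\mathsf X^n}$ is the kernel of $G\to(G/K)\wr\operatorname{Sym}(\mathsf X^n)$. It is therefore normal, with virtually polycyclic quotient. For $|w|=n$, its intersection with $G_w^0$ is $\prod_{|v|=n,\,v\ne w}K_v$. It follows that $G_w^0$ is finitely generated.

*Step 1: a map to the boundary.* Put $Z=G/H$. By (a), $K^{\mathsf X^n}$ has finitely many orbits in $Z$, and $A$ is essential in each. The group $G$ permutes these orbits transitively and acts faithfully on $Z$. So the image of $K^{\mathsf X^n}$ on an orbit is never virtually abelian. By (b), exactly one factor $K_w$ has infinite image on a given orbit, and this image is not virtually abelian.

Let $Z_w$ be the union of the orbits that select $w$. Since $K_{wx}\le K_w$, we have $Z_{wx}\subset Z_w$ for $x\in\mathsf X$. We obtain an equivariant map $z\mapsto\xi(z)$ from $Z$ to the boundary. In particular $H\le G_\xi$, where $\xi=\xi(H)$.

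*Step 2: the groups $G_w^0$ have finite orbits in $Z_w$.* The group $G_w^0\times K_w$ preserves $Z_w$ and contains $K^{\mathsf X^n}$. Apply (b) to one of its orbits in $Z_w$. The image of $K_w$ is not virtually abelian, so the image of $G_w^0$ is finite.

Call a subset of $Z$ *split* if it meets both $A$ and its complement. Since $G_w^0$ is finitely generated, the union $E_w$ of its split orbits in $Z_w$ is finite.

*Step 3: descent to germs.* The sets $[z]=G^0_{\xi(z)}z$ form a $G$-invariant partition of $Z$. The set $\bar Z$ of classes maps onto every level of the tree, so it is infinite. Fix a finite generating set of $G$. Let $\Sigma\subset\bar Z$ be the finite set of classes containing an endpoint of a Schreier edge between $A$ and its complement.

Suppose that $[z]$ is split and lies in an infinite component of the Schreier graph of $\bar Z$ with $\Sigma$ removed. We may assume that $z\in A$. Choose $z'\in[z]\setminus A$, and a prefix $w$ of $\xi(z)$ with $z'\in G_w^0z$. If $g$ is read along a path in $\bar Z\setminus\Sigma$ starting at $[z]$, then $gz\in A$ and $gz'\notin A$. Hence $gz\in E_{gw}$. This puts infinitely many points in the finite set $\bigcup_{|v|=|w|}E_v$, a contradiction.

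So only finitely many classes are split. Each of them has a translate that is not split. Since $A$ is commensurated, each split class therefore meets $A$ or its complement in a finite set. After changing $A$ by a finite set, we may assume that it is a union of classes.

Some set $gA\triangle A$ is then non-empty, finite, and a union of classes. Thus all classes have the same finite size $d=[G^0_\xi:H\cap G^0_\xi]$. By (d), $H$ has finite index in $G_\xi$, and the map $G/G^0_\xi\to\bar Z=G/HG^0_\xi$ has fibres of finite size $d'$. Let $\widetilde A\subset G/G^0_\xi$ be the preimage of the image of $A$ in $\bar Z$. Then $\nu_A=(d/d')\nu_{\widetilde A}$. ∎

*Proof of Corollary 3.* Fix $f\in[K,K]$ with $f\neq1$. Let $f_n$ be the copy of $f$ acting below some vertex of level $n$. The sequence $(f_n)$ takes infinitely many values.

Let $A$ be an essential subset of a transitive $G$-set. If the action is faithful, then $\nu_A(f_n)$ is bounded, by Theorem 2 and (c). If it is not faithful, then its kernel contains $f_n$ for all large $n$, by §2.2. So, by §2.1, every cardinal-definite function is bounded on $(f_n)$, and none is proper.

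The Basilica group $\mathcal B$ is finitely generated, contracting and self-replicating. Its commutator subgroup $K$ is non-trivial and satisfies $K^{\mathsf X}\le K$ and $\mathcal B/K\cong\mathbb Z^2$ [GZ]. Francoeur proved that $K$ is finitely generated [Fra, §4]. So $\mathcal B$ satisfies the hypotheses of Theorem 2. ∎
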